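# Uniform BV bounds for quasilinear relaxation systems, by an exponentially weighted Glimm functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quasilinear 2×2 relaxation systems with genuinely nonlinear or linearly degenerate fields that satisfy the strict subcharacteristic condition. For all small BV data we prove global existence of entropy solutions, total variation and $L^1$-stability bounds independent of the relaxation time, and convergence to the Kruzhkov solution of the equilibrium law. For $n\times n$ systems with such fields, under the Shizuta–Kawashima condition, we remove the zero-mass hypothesis from Dafermos's global existence theorem.

## 1. Introduction

Consider
$$U_t+F(U)_x+\varepsilon^{-1}G(U)=0,\qquad U(0,x)=U_0(x),\qquad x\in\mathbb R,\tag{1}$$
where $F,G$ are smooth near $0\in\mathbb R^n$ and $F(0)=G(0)=0$. Throughout, the system is strictly hyperbolic and each field is genuinely nonlinear or linearly degenerate.

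Put $A=DF(0)$ and $B=DG(0)$. Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $A$, with dual bases $r_i,l_i$ of right and left eigenvectors, and put $b_{ij}=l_iBr_j$.

### Previous results

If $(b_{ij})$ is strictly diagonally dominant, small BV solutions are global and $L^1$-stable [DH, AG2]. This condition fails whenever (1) contains a conservation law, as relaxation systems do. Two problems have remained open.

**Bounds uniform in $\varepsilon$.** Liu [L] identified the subcharacteristic condition as the stability condition for the general 2×2 system
$$u_t+f_1(u,v)_x=0,\qquad v_t+f_2(u,v)_x+\varepsilon^{-1}g(u,v)=0.\tag{2}$$
Chen, Levermore and Liu [CLL] treated the limit $\varepsilon\to0$ by compensated compactness, given uniform $L^\infty$ bounds. To my knowledge, uniform BV bounds have required special structure, such as:

- a linear flux (Natalini [N], and Bianchini [Bi] for the Jin–Xin model with any number of conservation laws);
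- the geometry of chromatography (Bressan–Shen [BS]);
- a special $p$-system, such as the isothermal one (Luo–Natalini–Yang [LNY], Amadori–Guerra [AG1]).

For the damped $p$-system with fixed $\varepsilon$, global BV solutions were constructed as perturbations of a constant state [D1] or of a diffusive profile [DP].

**Global existence for $n\times n$ systems with fixed $\varepsilon$.** The best general theorem is due to Dafermos [D3]. It assumes a dissipative convex entropy, the Shizuta–Kawashima condition, and smallness of $\operatorname{TV}U_0$ and $\int(1+x^2)|U_0|^2dx$. It also assumes that the conserved components have *zero total mass*. Chen and Zeng [CZ] pose the removal of this last restriction as an open problem. It has been removed for variants of the $p$-system [D1, D2], and in [CZ] for a chemotaxis model, with the decay $\operatorname{TV}U(t)=O(t^{-1/4})$.

### New results

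We use two alternative hypotheses.

**(R)** $n\ge2$, there is a row vector $e$ with $eG\equiv0$, and the $r_i$ can be normalized so that $er_i=1$ for all $i$ and $b_{ij}<0$ for $i\ne j$.

**(SK)** $G$ takes values in the range of $B$, and $Br_i\neq0$ for all $i$. In some inner product, $A$ is symmetric and $\langle BX,X\rangle\ge c|BX|^2$ with $c>0$.

Hypothesis (R) holds for (2) under the strict subcharacteristic condition at the origin:
$$g_v>0,\qquad \lambda_1<\lambda_*:=f_{1,u}-f_{1,v}\,g_u/g_v<\lambda_2 .$$
Indeed, $f_{1,v}\ne0$, since otherwise $\lambda_*$ would be an eigenvalue of $A$. So we can arrange $er_i=1$ with $e=(1,0)$. The columns of $(b_{ij})$ then sum to zero, $b_{11}+b_{22}=g_v$, and $\lambda_*=(b_{22}\lambda_1+b_{11}\lambda_2)/g_v$. Hence $b_{11},b_{22}>0$, which gives (R).

Hypothesis (SK) follows from Dafermos's structural assumptions, with the Hessian of the entropy as inner product.

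Write $\|\cdot\|$ for the $L^1(\mathbb R)$ norm. Solutions are the entropy solutions of the standard local theory, recalled in Section 2.

**Theorem 1.** *Assume (R). There are $\delta_0,L>0$, independent of $\varepsilon$, with the following properties. If $\|U_0\|_\infty+\operatorname{TV}U_0\le\delta_0$, then (1) has a global solution $U^\varepsilon$, with $\|U^\varepsilon\|_\infty\le L\delta_0$. Any two such solutions satisfy, for all $t\ge0$,*
$$\operatorname{TV}U^\varepsilon(t)\le L\operatorname{TV}U_0,\qquad \|U^\varepsilon(t)-V^\varepsilon(t)\|\le L\|U_0-V_0\|.$$
*Near $0$, the zeros of $G$ form a curve $M(u)$ with $eM(u)=u$. For each $t>0$, $U^\varepsilon(t)\to M(u(t))$ in $L^1_{\rm loc}$ as $\varepsilon\to0$, where $u$ is the Kruzhkov solution of*
$$u_t+f_*(u)_x=0,\qquad f_*=eF\circ M,\qquad u(0)=eU_0.\tag{3}$$

The data need not be integrable or in equilibrium, and $f_*$ need not be convex.

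**Theorem 2.** *Assume (SK) and $\varepsilon=1$. There are $\delta_0,L>0$ such that, if $\|U_0\|+\operatorname{TV}U_0\le\delta_0$, then (1) has a global solution. Any two such solutions satisfy*
$$\operatorname{TV}U(t)\le L\,\frac{\|U_0\|+\operatorname{TV}U_0}{\sqrt{1+t}},\qquad \|U(t)-V(t)\|\le L\|U_0-V_0\|.$$

Theorem 2 removes the zero-mass condition and the spatial weight, and it adds uniform $L^1$ stability.

There are two limitations. Dafermos's theorem does not need our standing assumption on the characteristic fields. Also, we do not obtain bounds uniform in $\varepsilon$ when there are several conserved quantities.

### Method

Coron, Ervedoza, Ghoshal, Glass and Perrollaz [CEGGP] stabilize conservation laws on an interval by inserting exponential weights in both parts of Glimm's functional. The motion of the fronts through the weights then produces dissipation.

We apply this idea in a narrow window that travels with the $i$-th characteristic field. The source damps the $i$-waves in the window. All other waves cross the window, and the weights turn this crossing into dissipation, which controls the off-diagonal part of the source.

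It follows that an entropy solution is a Lipschitz function plus an exponentially decaying error (Section 3). We combine this with an $L^1$ damping estimate (Section 4) and a duality argument (Section 5). Theorem 2 follows from the damping estimate and linear decay (Section 7).

## 2. The splitting scheme

The rescaling $(t,x)\mapsto(t/\varepsilon,x/\varepsilon)$ preserves the estimates of Theorem 1. We therefore take $\varepsilon=1$, except in Section 6. Unless stated otherwise, solutions and data have compact support in $x$, so $\|W\|_\infty\le\operatorname{TV}W$.

Both (R) and (SK) imply
$$d:=\tfrac12\min_i b_{ii}>0,$$
and only this is used in Sections 2–4. In those sections we choose linear coordinates in which the $i$-th wave curve at $0$ has the $i$-th basis vector as tangent. Then $A$ is diagonal, and the diagonal part of $B$ is $D=\operatorname{diag}(b_{ii})$.

Constants $c,C$ depend only on $F,G$, while $C_T$ may also depend on a time horizon $T$. The size $\delta$ is always chosen after $T$.

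### Facts from the literature

Let $S_t$ be the standard Riemann semigroup of $W_t+F(W)_x=0$. Fix $\Lambda$ larger than all wave speeds in absolute value. The following facts hold for small total variation.

**(F1) Front tracking** [Br, Chs. 7–8]. Front tracking approximations of accuracy $\eta$ converge to $S_t$ as $\eta\to0$.

A front $\alpha$ has a position $x_\alpha$, a signed strength $\sigma_\alpha$ and a family $k_\alpha$. Nonphysical fronts form family $n+1$; they have speed $\Lambda$ and total strength $O(\eta)$. The speed of a physical front is the characteristic speed of its left state, up to $O(|\sigma_\alpha|+\eta)$.

Two fronts *approach* if the left one has the larger family, or if they belong to the same genuinely nonlinear family and one is a shock. An interaction involves two approaching fronts $\alpha,\beta$. It changes the total signed strength of each family by $O(|\sigma_\alpha\sigma_\beta|)$. Glimm's functional $\Upsilon\asymp\operatorname{TV}$ decreases there by at least $c|\sigma_\alpha\sigma_\beta|$.

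**(F2) Stability** [BLY; Br, Ch. 8]. Let $q(a,b)\in\mathbb R^n$ be the strengths connecting $a$ to $b$ along Hugoniot curves. For two approximations $u,v$, put $q=q(u(x),v(x))$. The functional
$$\Phi=\sum_i\int(q_i^+\omega_i^++q_i^-\omega_i^-)\,dx\asymp\|u-v\|$$
increases by at most $O(\eta)$ per unit time. Each weight $\omega_i^\pm\in[1,2]$ equals $1$, plus a fixed multiple of a sum of wave strengths selected by family and position, plus a fixed multiple of the two interaction potentials.

**(F3) Local structure** [Br, §9.2]. Let $\mathcal R(x/t;a,b)$ denote the Riemann solution. For every $\xi$, as $h\downarrow0$,
$$\int_{|x-\xi|<\Lambda h}\big|S_hW-\mathcal R\big(\tfrac{x-\xi}h;W(\xi-),W(\xi+)\big)\big|\,dx=o(h).$$
For $a<\xi<b$,
$$\limsup_{h\downarrow0}\frac1h\int_{a+\Lambda h}^{b-\Lambda h}\big|S_hW-e^{-hDF(W(\xi))\partial_x}W\big|\,dx\le C\operatorname{TV}(W;(a,b))^2.$$

**(F4) Local existence** [AG2; CG1, Thm. 1.2]. For each small $\delta'>0$ there are $\tau,\delta''>0$ with the following property. Integrable data with $\operatorname{TV}U_0\le\delta''$ have an entropy solution on $[0,\tau]$, Lipschitz in time with values in $L^1$, such that $\operatorname{TV}U(t)\le\delta'$ and
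$$\|U(t+h)-S_hU(t)+hG(U(t))\|=o(h)\quad\text{as }h\downarrow0.\tag{4}$$

A *solution* is a Lipschitz curve of small total variation satisfying (4).

### Source steps

Let $E(a,b)$ be either $q(a,b)$ or the vector of wave strengths in the Riemann problem. It is $C^2$, with $E(a,a)=0$ and $D_bE(0,0)=I$. Hence $(D_a+D_b)E=O(|b-a|)$. Differentiating in $h$ gives, for $|a|,|b|,|p|,|p'|=O(\rho)$,
$$E(a+hp,b+hp')=E(a,b)+h(p'-p)+O\big(h\rho(|b-a|+|p'-p|)\big).\tag{5}$$

The next lemma adapts the splitting estimates of [AG2, CG2] and the error formula of [Br].

**Lemma 3.** *Fix $T$ and let $\delta$ be small. Take either $\Gamma=G$ and $\gamma=C$, or $\Gamma(W)=DW$ and $\gamma=-d$. For $\operatorname{TV}f\le\delta$ and small $h$, set*
$$\Psi_fW=S_hW+h\big(f-\Gamma(S_hW)\big).$$

*(a) If $\Psi$ is a composition of $k\le T/h$ such maps and $\operatorname{TV}W,\operatorname{TV}W'\le\delta$, then*
$$\operatorname{TV}\Psi W\le C_T\delta,\qquad\|\Psi W-\Psi W'\|\le Ce^{\gamma kh}\|W-W'\|.$$

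*(b) Let $W,W',f:[0,T]\to L^1$ be Lipschitz, with total variation at most $\delta$ at each time. Define*
$$\operatorname{res}_W(t)=\limsup_{h\downarrow0}h^{-1}\big\|W(t+h)-S_hW(t)-h\big(f(t)-\Gamma(W(t))\big)\big\|.$$
*Then*
$$\|W(t)-W'(t)\|\le Ce^{\gamma t}\|W(0)-W'(0)\|+C_T\int_0^t(\operatorname{res}_W+\operatorname{res}_{W'})\,ds.$$

*Proof.* (a) By density, take all data and forcings piecewise constant. Replace $S_h$ by front tracking, restarted after each source step. Resolving the nonphysical jumps at a restart changes $\Upsilon$ and $\Phi$ by $O(\eta)$. There are finitely many steps, so these errors vanish as $\eta\to0$.

By (5), a source step changes the wave strengths by a total of at most $Ch(\Upsilon+\delta)$. Gronwall's lemma gives $\Upsilon\le\rho:=C_T\delta$. Each weight $\omega_i^\pm$ therefore changes by $O(h\rho)$ in a source step.

The forcing is common to both functions, so (5) also gives
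$$q\mapsto(I-h\Gamma'(0))q+O(h\rho|q|).$$
Thus $\Phi$ is multiplied by at most $1+Ch$ in the first case, and by at most $1-2dh+C\rho h\le1-dh$ in the second. Now use (F2) and let $\eta\to0$.

(b) Put $\Delta_h(s)=\|W(s+h)-\Psi_{f(s)}W(s)\|$. Then $\Delta_h/h$ is bounded, and its upper limit is $\operatorname{res}_W$.

Run the scheme from $W(\theta)$ on the grid $t_k=\theta+kh$, where $0\le\theta<h$. By (a) and telescoping, at grid times up to $t$ it differs from $W$ by at most $C_T\sum_{t_k\le t-h}\Delta_h(t_k)$. The average of this sum over $\theta$ is $\int_0^{t-h}\Delta_h(s)h^{-1}ds$.

Do the same for $W'$, compare the two schemes by (a), and average over $\theta$. The reverse Fatou lemma, as $h\to0$, finishes the proof. ∎

Take $f=0$ and $\Gamma=G$. The proof shows that every solution is the limit of the splitting scheme, uniformly on $[0,T]$. So solutions are unique and propagate at speed at most $\Lambda$. By (a) and repeated use of (F4), data with total variation at most $\delta$ have solutions on all of $[0,T]$, with
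$$\operatorname{TV}U(t)\le C_T\delta,\qquad\|U(t)-V(t)\|\le C_T\|U_0-V_0\|.\tag{6}$$

For data without compact support, the solution is defined from the data $U_0\mathbf 1_{[-R,R]}$. On each bounded region it is independent of $R$ for large $R$.

## 3. The weighted Glimm functional

**Proposition 4.** *There are $\delta_1,\nu,C>0$ with the following property. If a solution satisfies $\operatorname{TV}U(t)\le\delta\le\delta_1$ on $[0,t^*]$, then for every interval $I$ and every $t\le t^*$,*
$$\operatorname{TV}(U(t);I)\le C\delta\big(|I|+e^{-\nu t}\big).$$

*Proof.* Fix $T$ and $0<\ell\le1$. Let $u$ be the front tracking approximation on $[0,T]$, with source steps $u\mapsto u-hG(u)$ at the times $t_k=kh$. Its initial datum samples $U_0$ on a grid whose mesh tends to zero with $\eta$. Its total wave strength is at most $\rho=C_T\delta$.

We let $\eta\to0$ first and then $h\to0$. We write $o(1)$ for errors that vanish uniformly in this limit. Define
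$$m(t)=\sup_{y\in\mathbb R}\sum_\alpha|\sigma_\alpha|e^{-|x_\alpha(t)-y|/\ell}\le\rho .$$
An interval of length $\ell$ carries total strength at most $Cm$.

By (5), a source step replaces a physical $k$-front of strength $\sigma$ by waves whose total strength in family $j$ is
$$\big(I-hB\big)_{jk}\,\sigma+O(h\rho|\sigma|).\tag{7}$$
Nonphysical fronts contribute $O(\eta)$ in total at each step. The variation of $\Upsilon$ gives
$$\sum_{\text{interactions in }[0,T]}|\sigma_\alpha\sigma_\beta|\le C_T\delta+o(1).\tag{8}$$

Fix a family $i\le n$ and a point $(t,y_0)$. Solve $\dot y=\lambda_i(\bar u(s,y))$ backward from $y(t)=y_0$, where $\bar u(s,y)$ is the mean of $u(s,\cdot)$ on $(y-\ell,y+\ell)$. Put $\xi_\alpha=(x_\alpha-y)/\ell$ and
$$\mathcal V=\sum_{k_\alpha=i}|\sigma_\alpha|e^{-|\xi_\alpha|},\qquad \mathcal T=\sum_{k_\alpha\ne i}|\sigma_\alpha|e^{-|\xi_\alpha|}.$$

**Step 1: waves crossing the window.** Set
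$$\psi_k(\xi)=\int_\xi^\infty e^{-|r|}dr\quad(k>i),\qquad \psi_k(\xi)=\int_{-\infty}^\xi e^{-|r|}dr\quad(k<i),$$
and
$$\mathcal Z=\ell\sum_{k_\alpha\ne i}|\sigma_\alpha|\psi_{k_\alpha}(\xi_\alpha).$$
For $k_\alpha\ne i$, the relative speed $\dot x_\alpha-\dot y$ has the sign of $k_\alpha-i$ and modulus at least $c$. So $\dot{\mathcal Z}\le-c\mathcal T$ between interactions and source steps.

We have $0\le\mathcal Z\le2\ell\rho$. By (7) and (8), the upward jumps of $\mathcal Z$ total at most $C_T\delta\ell+o(1)$. Hence $\int_0^t\mathcal T\,ds\le C_T\delta\ell+o(1)$.

Between jumps, $|\dot{\mathcal T}|\le C\rho/\ell$. The upward jumps of $\mathcal T$ total at most $C_T\delta+o(1)$. Thus $\mathcal T$ has bounded variation in time, uniformly in the approximation, and its Riemann sums have error $O(h)$. Therefore
$$h\sum_{t_k\le t}\mathcal T(t_k-)\le C_T\delta\ell+o(1).\tag{9}$$

**Step 2: the interaction potential.** Define
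$$\mathcal Q=\sum_{\{\alpha,\beta\}\text{ approaching}}|\sigma_\alpha\sigma_\beta|\,\Theta(\xi_\alpha,\xi_\beta),\qquad \Theta(\xi,\xi')=e^{-|\xi|/2-|\xi'|/2-2|\xi-\xi'|}.$$
Then $\Theta(\xi,\xi)=e^{-|\xi|}$ and $\Theta(\xi,\xi')\le e^{-|\xi|}e^{-|\xi-\xi'|}$. Consequently
$$\sum_\beta|\sigma_\beta|\Theta(\xi,\xi_\beta)\le e^{-|\xi|}m,\qquad\mathcal Q\le m^2.\tag{10}$$

Suppose $\alpha,\beta$ interact at the position $\xi$. Their pair disappears from $\mathcal Q$, and the outgoing fronts do not approach each other. For any third front, the total strength at the interaction point that approaches it increases by at most $C|\sigma_\alpha\sigma_\beta|$. By (10),
$$\Delta\mathcal Q\le-(1-Cm)e^{-|\xi|}|\sigma_\alpha\sigma_\beta|,\qquad\Delta\mathcal V\le Ce^{-|\xi|}|\sigma_\alpha\sigma_\beta|.$$
So, for a fixed large $C_0$ and small $\delta$, the functional $J=\mathcal V+C_0\mathcal Q$ does not increase at interactions.

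**Step 3: transport and damping.** An $i$-front satisfies
$$|\dot x_\alpha-\dot y|\le Cm(1+|\xi_\alpha|)+C\eta.$$
Summing over intervals of length $\ell$ gives $\sum_\alpha|\sigma_\alpha|(1+|\xi_\alpha|)e^{-|\xi_\alpha|}\le Cm$. Also $\dot{\mathcal Q}\le C\mathcal Q/\ell$. Thus, between jumps,
$$\dot J\le C(m^2+\eta)/\ell.$$
At a source step, (7), (10) and $b_{ii}\ge2d$ give
$$J(t_k+)\le(1-dh)J(t_k-)+Ch\big(m(t_k-)^2+\mathcal T(t_k-)\big)+C\eta.$$

Combine these inequalities with (9) and $J(0)\le2m(0)$. Sum over $i$ and take the supremum over $y_0$. This yields
$$m(t)\le Ce^{-dt}m(0)+C_T\Big(\delta\ell+\ell^{-1}\sup_{s<t}m(s)^2\Big)+o(1).\tag{11}$$

**Step 4: iteration over scales.** Put $\mu(W,\ell)=\sup_y\operatorname{TV}(W;(y,y+\ell))$. Suppose $\mu(U_0,\ell)\le K\delta\ell$, where $K\ge1$ will be chosen below. For some $C_1\ge1$ independent of $T$ and $K$, we have $m(0)\le C_1K\delta\ell$, and the first term in (11) is at most $C_1Ke^{-dt}\delta\ell$.

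Fix $C_T$ as in (11). Require $K\ge3C_T$ and $(4C_1K)^2\delta\le1$. As long as $m\le4C_1K\delta\ell$ on $[0,t)$, sufficiently fine approximations satisfy
$$m(t)\le(C_1Ke^{-dt}+3C_T)\delta\ell\le2C_1K\delta\ell.$$
Since $m$ is right-continuous, this bound persists on $[0,T]$. Lower semicontinuity of the variation gives
$$\mu(U(t),\ell)\le C_2(C_1Ke^{-dt}+3C_T)\delta\ell,\qquad0\le t\le T,\tag{12}$$
with $C_2$ independent of $T$.

Now choose $T$ so that $C_1C_2e^{-dT}\le\frac14$. Then choose $K$ so that also $K\ge12C_2C_T$, and finally choose $\delta_1$. We obtain
$$\mu(U(T),\ell/2)\le\mu(U(T),\ell)\le K\delta\ell/2.$$

The starting hypothesis holds for $\ell=1$. By induction, $\mu(U(kT),2^{-k})\le K\delta2^{-k}$ whenever $kT\le t^*$. By (12), $\mu(U(t),2^{-k})\le C\delta2^{-k}$ for $kT\le t\le(k+1)T$. Cover $I$ by open intervals of length $2^{-k}$ and take $\nu=(\log2)/T$. ∎

## 4. An $L^1$ damping estimate

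We first compute the effect of a Lipschitz perturbation on the homogeneous flow.

**Lemma 5.** *If $z$ is Lipschitz and $\operatorname{TV}V+\operatorname{TV}z\le\delta$ is small, then*
$$\limsup_{h\downarrow0}h^{-1}\|S_h(V+z)-S_hV-z+hAz_x\|\le C\delta\|z_x\|.$$

*Proof.* We claim that, for small states $a,b,\zeta$,
$$\int_{-\Lambda}^\Lambda|\mathcal R(y;a+\zeta,b+\zeta)-\mathcal R(y;a,b)-\zeta|\,dy\le C|\zeta||b-a|.\tag{13}$$
Write
$$\mathcal R(y;a,b)=a+\sum_i\sigma_i\int_0^1R_i(\theta)\mathbf 1_{\{y>s_i(\theta)\}}\,d\theta.$$
For a rarefaction, $R_i,s_i$ are the eigenvector and eigenvalue at parameter $\theta\sigma_i$ on the wave curve. For a shock or contact, they are the jump divided by $\sigma_i$ and the speed. The two definitions agree at $\sigma_i=0$, so $R_i,s_i$ are Lipschitz in $(a,b)$. A shift by $\zeta$ changes them by $O(|\zeta|)$, and changes $\sigma_i$ by $O(|\zeta||b-a|)$. This proves (13).

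Fix $\kappa>0$. Partition a large interval containing the supports into finitely many open intervals $I$ with $\operatorname{TV}(V;I)+\operatorname{TV}(z;I)\le\kappa$.

By (F3) and (13), the $\Lambda h$-neighborhoods of the partition points contribute at most $C\|z\|_\infty\operatorname{TV}V$ to the upper limit.

On the rest of each $I$, use (F3) to replace the two flows by linear flows with matrices $A'=DF((V+z)(\xi))$ and $A''=DF(V(\xi))$, where $\xi\in I$. The total cost is at most $C\kappa\delta$.

The spectral formula $e^{-hA'\partial_x}V-V=\sum_iP_i'\,(V(\cdot-\lambda_i'h)-V)$ shows that $(e^{-hA'\partial_x}-e^{-hA''\partial_x})V$ has $L^1$ norm at most $Ch\|z\|_\infty\operatorname{TV}(V;I)$ there. Finally,
$$e^{-hA'\partial_x}z-z+hAz_x=h(A-A')z_x+o(h)\quad\text{in }L^1,$$
and $|A-A'|\le C\delta$. Sum over $I$, use $\|z\|_\infty\le\|z_x\|$, and let $\kappa\to0$. ∎

Define the weak norm
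$$|w|_*=\sup\Big\{\int\varphi w\,dx:\ \varphi\in C_c^\infty,\ \|\varphi\|_\infty\le1,\ \|\varphi_x\|_\infty\le1\Big\},$$
where $\varphi$ is a row vector. The difference $w=U-V$ of two solutions satisfies
$$w_t+(\tilde Aw)_x+\tilde Bw=0,\qquad(\tilde A,\tilde B)=\int_0^1(DF,DG)(V+\theta w)\,d\theta.\tag{14}$$

**Proposition 6.** *There are $\delta_2,C>0$ such that, if $\operatorname{TV}U(t),\operatorname{TV}V(t)\le\delta_2$ on $[0,t^*]$, then for $a\in\{0,\frac12\}$,*
$$\sup_{t\le t^*}(1+t)^a\|w(t)\|\le C\|w(0)\|+C\sup_{t\le t^*}(1+t)^a|w(t)|_*.$$

*Proof.* We apply a localized form of Dafermos's redistribution of damping [D2] to the difference $w$. Write $\delta=\delta_2$.

Let $H(x)=(1-x)\mathbf 1_{(0,1)}(x)$, so that $(H*w)_x=w-\mathbf 1_{(0,1)}*w$. Convolution with either kernel maps bounded functions to bounded Lipschitz functions. By duality,
$$\|H*w\|+\|\mathbf 1_{(0,1)}*w\|\le C|w|_*.$$

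Define $N_{ii}=0$ and $N_{ij}=-B_{ij}/(\lambda_i-\lambda_j)$ for $i\neq j$. Then $AN-NA=D-B$. Put $z=N\,H*w$. This function is Lipschitz in $x$ and $C^1$ in time with values in $L^1$. It satisfies
$$\operatorname{TV}z\le C\delta,\qquad\|z_x\|\le C\|w\|,\qquad\|z\|\le C|w|_*.$$
By (14),
$$\|z_x-Nw\|+\|z_t+NAw\|\le C(\delta\|w\|+|w|_*).$$

Use Lemma 3(b) with $\Gamma=D$ and $f=DU-G(U)$. Then $\operatorname{res}_U=0$. By (4) and Lemma 5,
$$\operatorname{res}_{V+z}\le\|G(U)-G(V)-Dw+Dz+z_t+Az_x\|+C\delta\|z_x\|.$$
The principal term $(B-D+AN-NA)w$ vanishes. Hence $\operatorname{res}_{V+z}\le C(\delta\|w\|+|w|_*)$. Together with (6), this gives
$$\|w(T)\|\le(Ce^{-dT}+C_T\delta)\|w(0)\|+C_T\sup_{[0,T]}|w|_*.$$

Choose $T$, and then $\delta$, so that the first coefficient is at most $1/(2+2T)$. For $t\ge T$, apply the inequality on $[t-T,t]$ and use $1+t\le(1+T)(1+t-T)$. For $t\le T$, use (6). Taking the weighted supremum and absorbing half of it proves the claim. ∎

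## 5. Theorem 1: the uniform estimates

Normalize the $r_i$ as in (R). Suppose first that $\operatorname{TV}U(t),\operatorname{TV}V(t)\le\delta$ on $[0,t^*]$, where $\delta\le\min(\delta_1,\delta_2)$. All constants below are independent of $t^*$.

**Regular coefficients.** Let $\hat U(t)=\varrho_{\ell(t)}*U(t)$, where $\varrho_\ell$ is a standard mollifier and $\ell(t)=e^{-\nu t}$. Proposition 4 gives
$$|\hat U-U|\le C\delta e^{-\nu t},\qquad|\hat U_x|+|\hat U_t|\le C\delta.$$
For the time derivative, use
$$\hat U_t=-\varrho_\ell*(F(U)_x+G(U))+\dot\ell\,\partial_\ell(\varrho_\ell*U),$$
and note that the variation on an interval of length $2\ell$ is at most $C\delta\ell$.

Define $\hat V$ in the same way, and define $\hat A,\hat B$ from $\hat U,\hat V$ as in (14). These matrices are $C^1$ in $t$ and smooth in $x$, and their first derivatives are $O(\delta)$. Moreover
$$e\hat B=0,\qquad|\hat A-\tilde A|+|\hat B-\tilde B|\le C\delta e^{-\nu t}.\tag{15}$$
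Let $\hat\lambda_i,\hat r_i,\hat l_i$ be the eigenvalues and dual eigenvectors of $\hat A$, normalized by $e\hat r_i=1$. Then $\sum_i\hat l_i=e$.

**A maximum principle for the adjoint.** Fix $t\le t^*$. Solve the linear strictly hyperbolic system
$$\varphi_s+\varphi_x\hat A-\varphi\hat B=0$$
backward from $\varphi(t)\in C_c^\infty$. Put $\varphi_i=\varphi\hat r_i$ and $\mathcal D_i=\partial_s+\hat\lambda_i\partial_x$. Then
$$\mathcal D_i\varphi_i=\sum_j\beta_{ji}\varphi_j,\qquad\beta_{ji}=\hat l_j(\hat B\hat r_i+\mathcal D_i\hat r_i)=b_{ji}+O(\delta).$$
Since $e\hat B=0$ and $e\hat r_i=1$, we have the exact identity $\sum_j\beta_{ji}=0$. By (R), $\beta_{ji}<0$ for $j\ne i$ when $\delta$ is small. Hence
$$-\mathcal D_i\varphi_i=\sum_{j\ne i}|\beta_{ji}|(\varphi_j-\varphi_i).$$
The maximum principle, applied backward in time, gives
$$\max_i\|\varphi_i(s)\|_\infty\le\max_i\|\varphi_i(t)\|_\infty,\qquad s\le t.\tag{16}$$

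**A gradient bound.** Put $p=\varphi_x$ and $p_i=p\hat r_i$. Differentiating the adjoint system gives
$$\mathcal D_ip_i=\sum_jb_{ji}p_j+O(\delta|p|+\delta|\varphi|).$$
Since $\mathcal D_i=\mathcal D_j+(\hat\lambda_i-\hat\lambda_j)\partial_x$, we also have
$$\mathcal D_i\varphi_j=(\lambda_i-\lambda_j)p_j+O(\delta|p|+|\varphi|).$$
Therefore
$$P_i=p_i-\sum_{j\ne i}\frac{b_{ji}\varphi_j}{\lambda_i-\lambda_j}\quad\text{satisfies}\quad\mathcal D_iP_i=b_{ii}P_i+O(\delta|p|+|\varphi|).$$
Integrate backward along characteristics, using $b_{ii}>0$ and (16). This gives $\sup|p|\le C\|\varphi(t)\|_{C^1}+C\delta\sup|p|$. So, for small $\delta$,
$$\|\varphi(s)\|_{C^1}\le C\|\varphi(t)\|_{C^1},\qquad s\le t.\tag{17}$$

**Duality.** By (14),
$$\frac d{ds}\int\varphi w\,dx=\int\big(\varphi_x(\tilde A-\hat A)-\varphi(\tilde B-\hat B)\big)w\,dx.$$
Put $Y=\sup_{[0,t^*]}\|w\|$. From (15) and (17),
$$\Big|\int\varphi(t)w(t)\,dx-\int\varphi(s)w(s)\,dx\Big|\le C\delta e^{-\nu s}\|\varphi(t)\|_{C^1}Y.\tag{18}$$

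Taking $s=0$ gives $|w(t)|_*\le C\|w(0)\|+C\delta Y$. Proposition 6 then gives $Y\le C\|w(0)\|+C\delta Y$. Fix $\delta$ small enough to absorb the last term. We obtain
$$\|U(t)-V(t)\|\le L\|U_0-V_0\|.\tag{19}$$
Take $V=U(\cdot,\cdot+y)$ and use $\operatorname{TV}W=\sup_{y\neq0}\|W(\cdot+y)-W\|/|y|$. This gives
$$\operatorname{TV}U(t)\le L\operatorname{TV}U_0.$$

**Continuation.** Suppose the solution exists on $[0,k]$ with total variation at most $\delta$. Then $\operatorname{TV}U(k)\le L\delta_0$. By (6), it extends to $[0,k+1]$ with total variation at most $CL\delta_0$. This is at most $\delta$ if $\delta_0$ is small, so the solution is global.

For general data, the truncations have total variation at most $\operatorname{TV}U_0+2\|U_0\|_\infty$. After decreasing $\delta_0$ and increasing $L$, this gives existence and the $L^\infty$ bound. Estimate (19) passes to the limit by Fatou's lemma. The variation bound follows again by translation.

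## 6. Theorem 1: the relaxation limit

We restore $\varepsilon$ and decrease $\delta_0$ where necessary.

The matrix $(b_{ij})$ has zero column sums and negative off-diagonal entries. By the Perron–Frobenius theorem, $0$ is a simple eigenvalue of $B$, with an eigenvector $\pi$ satisfying $l_i\pi>0$ and $e\pi=1$. The spectrum of $B$ on $\ker e$ has positive real part. The implicit function theorem gives the equilibrium curve $M$, with $M'(0)=\pi$.

**Compactness.** Put $u^\varepsilon=eU^\varepsilon$ and $Z=U^\varepsilon-M(u^\varepsilon)\in\ker e$. Since $u^\varepsilon_t+(eF(U^\varepsilon))_x=0$, we have $\|u^\varepsilon(t)-u^\varepsilon(s)\|\le C|t-s|$. Also
$$Z_t+\varepsilon^{-1}\big(BZ+O(\delta_0|Z|)\big)=-F(U^\varepsilon)_x-M(u^\varepsilon)_t.$$
The right side is a measure of mass at most $C|t-s|$ on each strip $(s,t)\times\mathbb R$. Duhamel's formula and Gronwall's lemma give, on every interval $I$,
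$$\|Z(t)\|_{L^1(I)}\le Ce^{-ct/\varepsilon}\|Z(0)\|_{L^1(I)}+C\varepsilon.\tag{20}$$
By Helly's theorem, every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon\to u$ in $C([0,T];L^1_{\rm loc})$ for all $T$. By (20), $u$ is a weak solution of (3).

**Limits preserve order.** Let $u,v$ be such limits along a common sequence, where the small initial data may depend on $\varepsilon$. We claim that $u(0)\le v(0)$ implies $u\le v$. By finite propagation speed, truncation and further extraction, we may assume that all data are supported in one bounded interval.

Take $0<s<t$ and a scalar $\psi\in C_c^\infty$ with $|\psi|\le1$. Apply (16) and (18) in the rescaled variables, with terminal datum $\psi e$. Its $C^1$ norm there stays bounded as $\varepsilon\to0$. Scaling back, we find for $w=U^\varepsilon-V^\varepsilon$,
$$\int\psi\,(u^\varepsilon-v^\varepsilon)(t)\,dx\le\int\sum_i|\hat l_iw(s)|\,dx+O(e^{-\nu s/\varepsilon}).$$

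By (20), $w(s)=M(u^\varepsilon(s))-M(v^\varepsilon(s))+o(1)$ in $L^1$. Since $l_i\pi>0$, the numbers $\hat l_i(M(u^\varepsilon)-M(v^\varepsilon))$ all have the same sign. Their sum is $u^\varepsilon-v^\varepsilon$.

Let $\varepsilon\to0$, take the supremum over $\psi$, and let $s\to0$. This gives
$$\|u(t)-v(t)\|\le\|u(0)-v(0)\|.$$
Since $\int(u-v)\,dx$ is conserved, the claim follows, as in [CT].

**Entropy inequalities.** We use the argument of [CM] for monotone schemes. Fix $s\ge0$ and $|k|\le\|u\|_\infty$, and write $u\vee k=\max(u,k)$. Along a further subsequence, let $v$ be the limit obtained from the data $M(u(s)\vee k)$ at time $s$.

The constant $M(k)$ is a solution, so order preservation gives $v\ge u\vee k$ for $t\ge s$. For $0\le\theta\in C_c^\infty(\mathbb R)$,
$$\begin{aligned}\int\theta\,\big(u(t)\vee k-u(s)\vee k\big)\,dx&\le\int\theta\,(v(t)-v(s))\,dx\\&=(t-s)\int\theta'f_*(u(s)\vee k)\,dx+O((t-s)^2).\end{aligned}$$
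Hence $(u\vee k)_t+f_*(u\vee k)_x\le0$. Since $|u-k|=2(u\vee k)-u-k$, these are Kruzhkov's inequalities. For the remaining values of $k$ they follow from the equation.

By Kruzhkov's uniqueness theorem [K], the whole family converges. Together with (20), this proves Theorem 1. ∎

## 7. Proof of Theorem 2

Choose a Schwartz function $\chi$ with integral $1$ and compactly supported Fourier transform. For $\chi_R(x)=R\chi(Rx)$ we have
$$|w|_*\le\|\chi_R*w\|+CR^{-1}\|w\|.$$
Fix $R$ large and rename $\chi_R$ as $\chi$. Proposition 6 becomes
$$\sup(1+t)^a\|w(t)\|\le C\|w(0)\|+C\sup(1+t)^a\|\chi*w(t)\|,\qquad a\in\{0,\tfrac12\}.\tag{21}$$

Let $\mathcal G(t)$ be the Fourier multiplier $\hat\chi(\xi)e^{t\mathcal E(\xi)}$, where $\mathcal E(\xi)=-i\xi A-B$. The following linear estimate is standard [SK, Z, BHN]. We include a proof for our hypotheses.

**Lemma 7.** *For $k=0,1,2$, we have $\|\partial_x^k\mathcal G(t)g\|\le C(1+t)^{-k/2}\|g\|$. If $g$ takes values in the range of $B$, there is an additional factor $(1+t)^{-1/2}$.*

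*Proof.* Since $\langle BX,X\rangle\ge0$, the kernel and range of $B$ are orthogonal complements. Let $\Pi$ be the orthogonal projection onto the range, so that $|\Pi X|\asymp|BX|$. In an orthonormal eigenbasis of $A$, (SK) gives $\Pi_{jj}>0$.

The skew matrix with off-diagonal entries $\Sigma_{jk}=\Pi_{jk}/(\lambda_j-\lambda_k)$ satisfies $\Sigma A-A\Sigma=\operatorname{diag}\Pi-\Pi$. Along $\dot X=\mathcal E(\xi)X$,
$$\frac d{dt}\big(|X|^2-\kappa\xi\langle i\Sigma X,X\rangle\big)\le-c|\Pi X|^2-\kappa\xi^2\big(c|X|^2-|\Pi X|^2\big)+C\kappa|\xi||X||\Pi X|.$$
For small $\kappa>0$, this gives $|e^{t\mathcal E(\xi)}|\le Ce^{-c\xi^2t}$ on the support of $\hat\chi$.

Near $\xi=0$, an analytic similarity splits $\mathcal E$ into an exponentially stable block and a block $-i\xi A_0+O(\xi^2)$ on $\ker B$. Here $A_0=(I-\Pi)A|_{\ker B}$ is symmetric. Dividing the second block by $\xi$, we split it further according to the distinct eigenvalues $c_j$ of $A_0$.

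Thus, up to terms that decay exponentially together with their $\xi$-derivatives, the symbol of $\mathcal G(t)$ is
$$\sum_je^{-ic_j\xi t}\,P_j(\xi)\,e^{t\xi^2R_j(\xi)}\,Q_j(\xi).$$
Here $R_j$ is smooth, $P_j,Q_j$ are smooth and supported near $0$, and $Q_j(0)\Pi=0$.

We have $|e^{t\xi^2R_j}|\le Ce^{-c\xi^2t}$. By Duhamel's formula, its $\xi$-derivative is at most $Ct|\xi|e^{-c\xi^2t}$. So $m=\xi^kP_je^{t\xi^2R_j}Q_j$ satisfies
$$\|m\|_{L^2}\le C(1+t)^{-k/2-1/4},\qquad\|m'\|_{L^2}\le C(1+t)^{-k/2+1/4}.$$
The factor $e^{-ic_j\xi t}$ is a translation. The inequality $\|\check m\|_{L^1}\le C\|m\|_{L^2}^{1/2}\|m'\|_{L^2}^{1/2}$ therefore gives the first claim. On the range of $B$, the relation $Q_j(0)\Pi=0$ supplies one more factor $\xi$. ∎

Suppose that two solutions satisfy
$$\operatorname{TV}U(t),\ \operatorname{TV}V(t)\le\delta(1+t)^{-1/2}\quad\text{on }[0,t^*].\tag{22}$$
By (14),
$$\chi*w(t)=\mathcal G(t)w(0)-\int_0^t\Big(\partial_x\mathcal G(t-s)\big[(\tilde A-A)w\big]+\mathcal G(t-s)\big[(\tilde B-B)w\big]\Big)ds.$$
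The function $(\tilde B-B)w$ takes values in the range of $B$. Lemma 7 and (22) give
$$\|\chi*w(t)\|\le C\|w(0)\|+C\delta\,\sup\|w\|\int_0^t\frac{ds}{\sqrt{(1+t-s)(1+s)}}.$$
The integral is bounded independently of $t$. For small $\delta$, (21) therefore yields $\|w(t)\|\le L\|w(0)\|$. In particular, $\|U(t)\|\le L\|U_0\|$.

Now put $Y=\sup_{t\le t^*}(1+t)^{1/2}\operatorname{TV}U(t)$. The nonlinear terms $\mathcal N=(F(U)-AU,\ G(U)-BU)$ satisfy
$$\|\mathcal N(s)\|\le C\delta(1+s)^{-1/2}\|U_0\|,\qquad\operatorname{TV}\mathcal N(s)\le C\delta(1+s)^{-1}Y.$$
Differentiate Duhamel's formula with $V=0$. Put the new derivative on $\mathcal G$ for $s<t/2$, and on $\mathcal N$ for $s>t/2$. This gives
$$\begin{aligned}\|\partial_x\chi*U(t)\|&\le\frac{C\|U_0\|}{\sqrt{1+t}}+C\int_0^{t/2}\frac{\|\mathcal N(s)\|}{1+t-s}\,ds+C\int_{t/2}^t\frac{\operatorname{TV}\mathcal N(s)}{\sqrt{1+t-s}}\,ds\\&\le\frac{C(\|U_0\|+\delta Y)}{\sqrt{1+t}}.\end{aligned}$$

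Apply (21) with $a=\frac12$ to $w=U(\cdot,\cdot+y)-U$, and divide by $|y|$. We obtain $Y\le C(\operatorname{TV}U_0+\|U_0\|)+C\delta Y$. Fixing $\delta$ small gives
$$Y\le L(\operatorname{TV}U_0+\|U_0\|)\le L\delta_0.$$

If (22) holds on $[0,k]$, this bound and (6) extend it to $[0,k+1]$, provided $\delta_0$ is small compared with $\delta$. The solution is therefore global and satisfies both estimates. Truncation and lower semicontinuity give the result for all small data in $L^1\cap BV$. ∎
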